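\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\bmf}{\beta^{\rm mf}}
\newcommand{\bB}{\beta^{\rm B}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title[First-order transitions in Potts models]
{First-order transitions in Potts models: nearest-neighbor interactions
and real values of $Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the nearest-neighbor $Q$-state Potts model on $\Z^d$ has a
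first order transition, with a jump of the magnetization, a latent heat and
$Q+1$ coexisting Gibbs states, for all $Q\ge3$ if $d\ge5$, all $Q\ge4$ if
$d=4$, and all $Q\ge6$ if $d=3$. This leaves four of the pairs $d,Q\ge3$ for
which such a transition is conjectured. For Kac interactions in $d\ge2$ we
extend the theorem of Gobron and Merola to every real $Q>2$, with a range that
is uniform in $Q\ge Q_0>2$. We also show that the jump occurs at the critical
point, and that the free state has exponentially decaying connectivities
there. The proofs use a sharpened infrared bound and a Peierls estimate derived
from the FKG lattice condition.
\end{abstract}
\maketitle

\section{Introduction}

The Potts model is the basic example of a lattice system whose transition
changes order with a parameter. On the complete graph the transition is
continuous for $Q\le2$ and discontinuous for $Q>2$, \cite{Wu}. The same holds
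for the random-cluster model of Fortuin and Kasteleyn, where $Q$ is real,
\cite{BGJ}. On the square lattice the threshold is $Q=4$, \cite{DST},
\cite{DGHMT}. For nearest-neighbor interactions in $d\ge3$ the transition is
continuous for $Q=2$, \cite{ADS}, and by recent work for $1<Q<2$, \cite{WY}.
It is conjectured to be of first order for every integer $Q\ge3$, see
\cite{Wu}, \cite{BC}.

Apart from the planar nearest-neighbor case, the proofs of discontinuity known
to us need a large parameter. This is $Q$ in \cite{KS}, \cite{LMMRS}, the
dimension in the work of Biskup and Chayes \cite{BC}, and the range of a
reflection positive interaction in \cite{BCC}. Gobron and Merola \cite{GM}
treated Kac potentials of finite range $\ga^{-1}$ by Pirogov--Sinai theory.
For $d\ge2$, an integer $Q\ge3$ and $\ga$ small depending on $Q$, they found a
temperature at which $Q+1$ Gibbs states coexist.

We improve this theorem in two directions.

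\begin{itemize}
\item For integer $Q\ge3$ and $d\ge3$, the conclusion of \cite{GM} holds
for \emph{nearest-neighbor} interactions, except possibly when
\begin{equation}\label{exc}
(d,Q)\in\{(3,3),\ (3,4),\ (3,5),\ (4,3)\}.
\end{equation}
In particular it holds for the three-state model in every dimension $d\ge5$.
\item For Kac potentials in $d\ge2$ the transition is of first order for every
\emph{real} $Q>2$. The kernel need not be smooth or isotropic, and one range
serves for all $Q\ge Q_0>2$. The jump takes place at the point where long range
order sets in.
\end{itemize}

The first result falls short of the full conjecture in two ways. The pairs
\eqref{exc} remain open. Also, as in \cite{BC}, we do not exclude a weakly
magnetized phase just before the jump. It would be excluded by the conjectured
uniqueness of the supercritical random-cluster measure, \cite{Gr}. For Kac
potentials we do exclude such a phase, but we do not recover the description of
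the ordered states and the rate $\ga^{1/2}$ obtained in \cite{GM}.

Both proofs look only at the set of sites carrying one given color. Its law is
that of an Ising model perturbed by a monotone ferromagnetic interaction. The
Ising model is the rank two approximation of Bencs, Borb\'enyi and Csikv\'ari
\cite{BBC}, and the FKG property is that of the fuzzy Potts model \cite{Ha}.

For nearest neighbors we show that the density of this set cannot be near
$1/2$. Excluding a value of the order parameter by an infrared bound is an idea
of Fr\"ohlich, Simon and Spencer \cite{FSS}. To reach dimensions three to five
we need a better constant in that bound. We obtain it from the spectral
representation of the transfer matrix; see \cite{So} for this representation
and \cite{BF} for an earlier improvement for discrete spins.

For real $Q$ reflection positivity is not available. We replace it by applying
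the many-function form \cite{RS}, \cite{AK} of the Ahlswede--Daykin inequality
to all the symmetric images of an event. This gives a Peierls estimate without
any comparison of the free energies of the competing phases.

Section 2 contains the definitions and the two theorems. Section 3 introduces
the marked spins, the scales and the contours, and Section 4 lists the
intermediate results. Section 5 treats the marked spins and Section 6 the
nearest-neighbor model. Sections 7 and 8 deal with Kac potentials. Two
appendices collect the mean field and numerical computations.

\section{Model and main results}

\head{Spins and clusters:} Let $d\ge2$, let $Q>2$ be real, and put $s=Q-1$. We
write $|x|$ for the sup norm. An interaction is an even function
$J:\Z^d\to[0,\infty)$ of finite support, with $J(0)=0$ and $\sum_xJ(x)=1$. The
edges are the pairs $e=\{x,y\}$ with $J_e=J_{xy}:=J(x-y)>0$. For integer $Q$,
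the Potts Hamiltonian is $-\sum_{\{x,y\}}J_{xy}{\bf 1}_{\sigma_x=\sigma_y}$.
For real $Q$, the random-cluster measure on a finite graph gives a set $\omega$
of open edges with $k(\omega)$ clusters the weight
\[
Q^{k(\omega)}\prod_{e\in\omega}v_e,\qquad v_e=e^{\beta J_e}-1 .
\]
Let $\phi^0_\La,\phi^1_\La$ be the free and wired measures in a box $\La$, and
$\phi^0_\beta,\phi^1_\beta$ their limits. Set
\[
\theta^i(\beta)=\phi^i_\beta(0\lra\infty),\qquad
\rho^i(\beta)=\frac1Q+\frac sQ\,\theta^i(\beta),\qquad
\beta_c=\inf\{\beta:\theta^1(\beta)>0\}.
\]
For integer $Q$, $\rho^1$ is the density of the favored color in an ordered
state. Besides the FKG inequality and the comparison of boundary conditions, we
use these standard facts, \cite{ACCN}, \cite[Chapters 3--5]{Gr}.
\begin{itemize}
\item[(F1)] $\theta^1$ is the decreasing limit of $\phi^1_\La(0\lra\La^c)$. It
is nondecreasing, right continuous, and tends to $1$ as $\beta\to\infty$.
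\item[(F2)] $\phi^0_\beta(x\lra y)$ is the increasing limit of
$\phi^0_\La(x\lra y)$, and is left continuous in $\beta$. For nearest neighbors
the infinite cluster is unique, so $\phi^0_\beta(x\lra y)\ge\theta^0(\beta)^2$.
\item[(F3)] $\phi^0_\beta$ and $\phi^1_\beta$ are ergodic. They coincide
exactly when the pressure is differentiable at $\beta$. In particular
$\theta^0>0$ on $(\beta_c,\infty)$.
\end{itemize}

We say that a \emph{first order transition} occurs at $\beta$ if
$\theta^0(\beta)<\theta^1(\beta)$. By (F3) there is then a latent heat. For
integer $Q$ there are also $Q+1$ mutually singular, translation invariant DLR
measures, which implies the conclusion of \cite[Theorem 2.1]{GM}. Indeed, in
the state with boundary color $p$, that color has density $\rho^1$ almost
surely and the other colors have smaller density. In the free state every color
has density at most $\rho^0<\rho^1$.

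\head{Interactions:} The nearest-neighbor interaction is $J(\pm e_i)=1/(2d)$.
For the Kac interaction, let $\mathcal J$ be an even, Riemann integrable
probability density supported in the unit ball of $\mathbb R^d$, and put
\[
J(x)=\mathcal J(\ga x)\Big/\sum_{y\ne0}\mathcal J(\ga y),\qquad x\ne0 .
\]
This differs from $\ga^d\mathcal J(\ga x)$ by a constant factor tending to $1$
as $\ga\to0$.

\head{Mean field:} The mean field equation for the density $u$ of one color is
$u=F_\beta(u)$, and the mean field transition is at $\bmf$, where
\[
F_\beta(u)=\frac1{1+s\,e^{-\beta(Qu-1)/s}},\qquad \bmf=\frac{2s\log s}{s-1}.
\]
For nearest neighbors we use instead the Bethe value $\bB$, together with the
number $\Xi$:
\begin{equation}\label{Xi}
e^{\bB/2d}=\frac{s-1}{s^{1-1/d}-1},\qquad
\Xi=s^{-1/d}\Big(\frac{s-1}{s^{1-1/d}-1}\Big)^2 .
\end{equation}
Let $G_d$ be the expected number of visits of simple random walk on $\Z^d$ to
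its starting point, including time zero.

\head{Main results:}

\begin{thm}\label{thm:nn}
Consider the nearest-neighbor model with integer $Q$, and assume
\[
d\ge5,\ Q\ge3,\qquad\text{or}\qquad d=4,\ Q\ge4,
\qquad\text{or}\qquad d=3,\ Q\ge6 .
\]
Then $2G_d<(d-1)(\Xi-1)$. Define $\Delta>0$ by
$\Delta^2=1-2G_d/[(d-1)(\Xi-1)]$. There is a finite $\beta_t\ge\bB$ such that
\[
\rho^0(\beta_t)\le\lim_{\beta\uparrow\beta_t}\rho^1(\beta)\le\frac{1-\Delta}2,
\qquad \rho^1(\beta_t)\ge\frac{1+\Delta}2 .
\]
In particular a first order transition occurs at $\beta_t$.
\end{thm}

\begin{thm}\label{thm:kac}
Consider the Kac interaction in $d\ge2$. Let $Q_0>2$ and
$0<\eps<\frac12-\frac1{Q_0}$. There are $\bar\ga,c,C>0$ such that for all
$\ga<\bar\ga$ and all real $Q\ge Q_0$,
\[
\Big|\frac{\beta_c}{\bmf}-1\Big|\le\eps,\qquad
\rho^1(\beta_c)\ge\frac12-\eps,\qquad
\phi^0_{\beta_c}(0\lra x)\le C\ga^de^{-c\ga|x|}\quad(x\ne0).
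\]
In particular $\theta^0(\beta_c)=0<\theta^1(\beta_c)$, and a first order
transition occurs at $\beta_c$.
\end{thm}

\section{Marked spins, scales and contours}

\head{Marked spins:} Let $\T=(\Z/L\Z)^d$ with $L$ large, and let $\phi_\T$ be
the random-cluster measure on it. Mark each cluster independently with
probability $1/Q$, and let $r_x\in\{0,1\}$ indicate that $x$ is marked. We
write $P_L$ for the law of $(\omega,r)$ and $E_L$ for its expectation. The
weight of a marked cluster is $1$ and that of an unmarked one is $s$. Hence,
given $r$, the edges between marked sites are independent, and open with
probability $1-e^{-\beta J_e}$. Also
\begin{equation}\label{two}
E_Lr_x=Q^{-1},\qquad E_Lr_xr_y=Q^{-2}+sQ^{-2}\phi_\T(x\lra y).
\end{equation}

The number of clusters of $\omega$ in a set $A$ is $|A|-|\omega|+c(\omega)$,
where $c(\omega)$ is the number of independent cycles. Summing over $\omega$
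therefore gives $r$ the weight
\begin{equation}\label{W}
\begin{gathered}
W(r)=W_I(r)\,Y(\{x:r_x=0\}),\\
W_I(r)=\prod_xs^{1-r_x}\prod_{\{x,y\}}(1+v_{xy})^{r_xr_y}
\Big(1+\frac{v_{xy}}s\Big)^{(1-r_x)(1-r_y)} .
\end{gathered}
\end{equation}
Here $Y(A)$ is the expectation of $s^{c(\omega)}$ for independent percolation
on the edges inside $A$, with probabilities $v_e/(s+v_e)$. The factor $W_I$ is
an Ising weight:
\begin{equation}\label{ising}
\log W_I(r)=\text{const}-\frac12\sum_{\{x,y\}}K_{xy}(r_x-r_y)^2-H\sum_xr_x ,
\end{equation}
\[
K_{xy}=\log\big[(1+v_{xy})(1+v_{xy}/s)\big]\ge\beta J_{xy},\qquad
H=\log s-\frac12\sum_y\log\frac{1+v_{0y}}{1+v_{0y}/s}.
\]
We will use Bernoulli's inequality in the form
\begin{equation}\label{bern}
\log(1+v_e/s)\ge\beta J_e/s .
\end{equation}
Let $P_{L,h}$ be the law of $r$ with weight $W(r)e^{h\sum r_x}$. For integer
$Q$ it is the law of $({\bf 1}_{\sigma_x=1})$ in the Potts model with a field
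$h$ on color $1$. We put $\bar r=L^{-d}\sum_xr_x$ and $m_x=\sum_yJ_{xy}r_y$.

\head{Scales:} The rest of this section concerns the Kac interaction. Let
$I(u,p)=u\log\frac up+(1-u)\log\frac{1-u}{1-p}$.

\begin{defin}\label{def:adm}
A set $\mathcal A$ of pairs $(Q,\beta)$ is \emph{admissible for the levels}
$0<u_1<u_2<1$ if there are $\delta\in(0,1-u_2)$, $\zeta,\lambda\in(0,1)$ and
$c_0,C_0>0$ such that, throughout $\mathcal A$,
\begin{itemize}
\item[(A1)] $\beta\ge c_0\log Q$;
\item[(A2)] $F_\beta(u+\delta)<u$ and $I(u,F_\beta(u+\delta))\ge c_0\log Q$ for
$u_1\le u\le u_2+\delta$;
\item[(A3)] $\hat p:=F_\beta(u_1+\delta)^{1-\zeta}$ satisfies
$\beta\hat p\le\lambda$ and $Q\beta\hat p^{\,2}\le C_0$.
\end{itemize}
\end{defin}

Fix such data. Constants, and terms $o(1)$ as $\ga\to0$, may depend on these
data, on $d$ and on $\mathcal J$, but are uniform over $\mathcal A$. For a
small fixed $a>0$ put
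\[
\ell=\lfloor a/\ga\rfloor,\qquad N=\ell^d,\qquad R=\lceil2/a\rceil+1,\qquad
B_i=\ell i+\{0,\dots,\ell-1\}^d .
\]
We identify the cube $B_i$ with its index $i$, and take $L=M\ell$ with $M>4R$.
Cubes at distance more than $R$ do not interact. Since $\mathcal J$ is Riemann
integrable, we can choose $a$ so that for small $\ga$ and every $x$,
\begin{equation}\label{riem}
N\sum_j\max_{y\in B_j}J_{xy}\le1+\delta/4,\qquad N\max J\le\delta/4 .
\end{equation}
Moreover $\mathcal J$ is continuous and positive at some nonzero point. So, if
$a$ is small enough, there are $j_0>0$ and $z=z(\ga)\in\Z^d$ with $|z|\ge2$
such that
\begin{equation}\label{link}
J_{xy}\ge j_0\ga^d\qquad\text{if }x\in B_i,\ y\in B_j,\ |j-i-z|\le1 .
\end{equation}
We call such a pair $\{i,j\}$ a \emph{link}. Any two cubes $i,i'$ with
$|i-i'|\le1$ are both linked to $i+z$.

\head{Phase indicators and contours:} Let $\xi_i=N^{-1}\sum_{x\in B_i}r_x$. The
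cube $i$ is \emph{low} if $\xi_i\le u_1$, and \emph{high} otherwise. It is a
\emph{contour cube} if it is high and one of its $2d$ nearest neighbors $i'$
has $\xi_{i'}\le u_2$. A \emph{contour} is a maximal $*$-connected set $\Ga$ of
contour cubes, where $*$-neighbors are cubes at distance one. Its \emph{hull}
is the set of cubes within distance $|\Ga|+1$ of $\Ga$. A cube is
\emph{exterior} if it lies in no hull.

\section{Main steps of the proof}

The proofs of the statements in this section are given in Sections 5 to 8. The
first one holds for any interaction and any real $Q>2$.

\begin{prop}\label{prop:mark}
\begin{itemize}
\item[(i)] $Y\ge1$, $Y$ is increasing, and $\log Y$ is supermodular. In
particular $P_{L,h}$ satisfies the FKG lattice condition.
\item[(ii)] $P_L(r_x=1\mid r_y,\,y\ne x)\le F_\beta(m_x)$.
\item[(iii)] $P_L(r_x=1\mid r_y,\,y\notin\La)\le
\frac1Q+\frac sQ\phi^1_\La(x\lra\La^c)$ for a box $\La\ni x$.
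\item[(iv)] $\lim_{h\downarrow0}\limsup_{L\to\infty}
E_{L,h}|\bar r-\rho^1(\beta)|=0$.
\item[(v)] If $H>0$, then $\rho^1(\beta)\le1/2$.
\end{itemize}
\end{prop}

For nearest neighbors, write $w=e^{\beta/2d}-1$ and
\[
\kappa(\beta)=\frac{s}{w(w+Q)},\qquad
S(k)=L^{-d}E_{L,h}\Big|\sum_xr_xe^{ik\cdot x}\Big|^2,\qquad
\mathcal E(k)=\sum_{i=1}^d(2-2\cos k_i).
\]

\begin{thm}[Infrared bound]\label{thm:ir}
For the nearest-neighbor model with integer $Q$, any $\beta>0$, any $h$, any
$L\ge3$ and any nonzero $k\in(2\pi/L)(\Z/L\Z)^d$,
\[
S(k)\le\frac{d}{d-1}\,\frac{\kappa(\beta)}{\mathcal E(k)} .
\]
\end{thm}

This bound keeps $\rho^1$ away from $1/2$ once $\kappa$ is small enough. By (v),
$\rho^1$ cannot cross $1/2$ before $\bB$. Theorem \ref{thm:nn} follows because,
in the cases listed, $\kappa(\bB)$ is already small enough.

For Kac interactions the main estimate is the following. It needs no
assumption on $\beta$.

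\begin{thm}[Sorting inequality]\label{thm:sort}
Let $\mathcal F$ be a set of distinct links. Give each $e\in\mathcal F$ an
orientation $(i_e,j_e)$ and a threshold $t_e$. For every $\eta>0$,
\[
P_L\big(\xi_{i_e}\le t_e\text{ and }\xi_{j_e}\ge t_e+\eta
\text{ for all }e\in\mathcal F\big)
\le\exp\big\{-\tfrac12\beta j_0\ga^dN^2\eta^2|\mathcal F|\big\}.
\]
\end{thm}

Thus the density varies slowly. By (A2) it cannot stay between $u_1$ and $u_2$
either, and so contours are rare.

\begin{prop}[Peierls estimate]\label{prop:peierls}
There is $c_1>0$ such that for small $\ga$, all $(Q,\beta)\in\mathcal A$ and
every set $X$ of cubes,
\[
P_L(\text{all cubes of }X\text{ are contour cubes})\le Q^{-c_1N|X|}.
\]
\end{prop}

\begin{prop}\label{prop:alt}
For small $\ga$, each $(Q,\beta)\in\mathcal A$ satisfies at least one of
\begin{itemize}
\item[(O)] $\rho^1(\beta)\ge u_2-o(1)$;
\item[(D)] $\phi^0_\beta(0\lra x)\le C\ga^de^{-c\ga|x|}$ for all $x\ne0$.
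\end{itemize}
\end{prop}

Condition (O) passes to decreasing limits in $\beta$, and (D) to increasing
limits. Both will therefore hold at $\beta_c$.

\section{The marked spins: proof of Proposition \ref{prop:mark}}

(i) Let $x\notin A$. Sample the free random-cluster measure on $A$ with cluster
weight $s$. Open the edges from $x$ to $A$ independently, with probabilities
$v_e/(s+v_e)$. Let $n$ be the number of these edges that are open, and $n'$ the
number of clusters they reach. Then $Y(A\cup\{x\})/Y(A)$ is the expectation of
$s^{n-n'}$. The variable $n-n'$ is nonnegative and increasing in all the edges.
Since $s\ge1$, their law increases stochastically with $A$. So the ratio is at
least $1$ and increases with $A$. This proves the claims on $Y$, and the
lattice condition follows from \eqref{W} and \eqref{ising}.

(ii) Changing $r_x$ from $0$ to $1$ does not increase $Y$. By \eqref{bern} it
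multiplies $W_I$ by at most $s^{-1}\exp\{\beta m_x-\beta(1-m_x)/s\}$, which is
$F_\beta(m_x)/(1-F_\beta(m_x))$.

(iii) By (i) the conditional probability is largest when $r=1$ outside $\La$.
The conditional law of the edges meeting $\La$ is then $\phi^1_\La$. The
boundary cluster is marked, and the others are marked independently with
probability $1/Q$.

(iv) Fill $\T$ with large boxes separated by corridors as wide as the range of
$J$. By FKG and \eqref{two}, the $n$ corridor sites are all marked with
probability at least $Q^{-n}$. Given this event, every site is marked with
probability at least $\rho^1$. Jensen's inequality gives
$E_Le^{h\sum r_x}\ge Q^{-n}e^{h\rho^1L^d}$ for $h>0$. Since $n/L^d$ can be made
arbitrarily small, for every $\eps>0$ we have
\[
P_{L,h}(\bar r\le\rho^1-\eps)\le
\frac{e^{h(\rho^1-\eps)L^d}}{E_Le^{h\sum r_x}}\longrightarrow0
\qquad(L\to\infty).
\]
On the other hand $E_{L,h}\bar r\le P_{L,h}(r_0=1\mid r=1\text{ off }\La)$. The
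right side does not depend on $L$, and tends to $\rho^1$ when $h\downarrow0$
and then $\La\uparrow\Z^d$. The two bounds give (iv).

(v) For $0<h\le H$, the weight $We^{h\sum r_x}$ is a zero field ferromagnetic
Ising weight times a decreasing function of $r$. By FKG,
$E_{L,h}\bar r\le1/2$. Now use (iv). \qed

\section{Infrared bound and the nearest-neighbor transition}

\subsection{Proof of Theorem \ref{thm:ir}}
Let $\psi(p,p')=1+w{\bf 1}_{p=p'}$, a positive definite $Q\times Q$ matrix. The
transfer matrix of the Potts model in direction $i$ is $T=V^{1/2}\Psi V^{1/2}$.
Here $\Psi$ is the tensor product of one copy of $\psi$ for each site of a
layer, and $V$ is the positive diagonal matrix of the weights within a layer.
So $T$ is real, symmetric and positive definite, and $Z=\Tr T^L$.

Let $\Pi$ be the projection on color $1$, and $\Pi_x$ its copy at the site $x$
of a layer. Fix the components $k^\perp$ of $k$ other than $k_i$, and define
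\[
A=L^{-(d-1)/2}\sum_xe^{ik^\perp\cdot x}\,\Pi_x,\qquad
S_n=Z^{-1}\Tr\big(\bar A\,T^nA\,T^{L-n}\big),\quad n\in\Z .
\]
For $0\le n\le L$ this is a correlation between two layers, and
$S(k)=\sum_{n=0}^{L-1}e^{ik_in}S_n$. We will also use $n=-1$. Put
$b=S_{-1}-S_1$.

\head{Step 1: computation of $b$.} By cyclicity, $b$ is the Fourier transform of
\[
Z^{-1}\Tr\big[(T\Pi_xT^{-1}\Pi_yT-\Pi_xT\Pi_y)\,T^{L-1}\big].
\]
We have $T\Pi_xT^{-1}\Pi_yT=V^{1/2}\Psi\Pi_x\Psi^{-1}\Pi_y\Psi V^{1/2}$. For
$x\ne y$ the tensor structure turns this into $\Pi_yT\Pi_x$, the transpose of
$\Pi_xT\Pi_y$, so the trace vanishes. For $x=y$ only one edge weight is
modified. Hence $b$ depends neither on $k^\perp$ nor on $i$, and
\[
b=E_{L,h}\,\frac{(\psi\Pi\psi^{-1}\Pi\psi-\Pi\psi\Pi)(\sigma_x,\sigma_{x'})}
{\psi(\sigma_x,\sigma_{x'})}
\]
for an edge $\{x,x'\}$. Put $\alpha=\psi^{-1}(1,1)=(w+s)/[w(w+Q)]$. Then
\[
(\psi\Pi\psi^{-1}\Pi\psi)(p,p')=\alpha\,\psi(p,1)\psi(1,p'),\qquad
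\alpha(1+w)=1+\kappa .
\]
The integrand therefore equals $\kappa$ if $r_x=r_{x'}=1$, equals $1+\kappa$ if
$r_x\ne r_{x'}$, and equals $\alpha/\psi(\sigma_x,\sigma_{x'})$ if
$r_x=r_{x'}=0$. In particular $b>0$.

Consider the last case. Given $r$, the unmarked spins form an $s$-state Potts
ferromagnet in zero field. The conditional mean of $1/\psi$ is $1/(1+w\pi)$,
where $\pi$ is the probability that $\sigma_x=\sigma_{x'}$ in that model with
the edge $\{x,x'\}$ removed. The random-cluster representation gives
$\pi\ge1/s$, and $\alpha/(1+w/s)=\kappa$. Consequently
\begin{equation}\label{b}
b\le\kappa+P_{L,h}(r_x\ne r_{x'}).
\end{equation}

\head{Step 2: spectral representation.} Take a real orthonormal eigenbasis of
$T$, with eigenvalues $\lambda_\mu>0$. The matrix $A$ is symmetric in this
basis, so
\[
S_n=Z^{-1}\sum_{\mu,\nu}|A_{\mu\nu}|^2\lambda_\mu^{L-n}\lambda_\nu^{\,n}.
\]
The terms with $\lambda_\mu=\lambda_\nu$ add a nonnegative constant to $S_n$.
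They contribute nothing to $b$, and nothing to $S(k)$ unless $k_i=0$. The other
terms pair up into nonnegative multiples of $t^n+t^{L-n}$ with $0<t<1$. Writing
$y=2-2\cos k_i$, we have
\[
\sum_{n=0}^{L-1}e^{ik_in}(t^n+t^{L-n})=
\frac{(1-t^L)(t^{-1}-t)}{(t+t^{-1}-2)+y}.
\]
The numerator is the value of $t^n+t^{L-n}$ at $n=-1$ minus its value at $n=1$.
Thus there are $a_j\ge0$ and $d_j>0$, depending on $k^\perp$, with
$\sum_ja_j=b$, such that $f(y)=\sum_ja_j/(d_j+y)$ satisfies
\[
S(k)=f(y)\quad\text{if }k_i\ne0,\qquad S(k)\ge f(0)\quad\text{if }k_i=0 .
\]
By the Cauchy--Schwarz inequality $f^2\le-bf'$, that is, $(1/f)'\ge1/b$.
Therefore
\[
\frac1{S(k)}\ge\frac1{S(k|_{k_i=0})}+\frac{2-2\cos k_i}b .
\]
Applying this in each direction in turn gives $S(k)\mathcal E(k)\le b$.

\head{Step 3: elimination of $b$.} By Parseval's identity,
\[
d\,P_{L,h}(r_x\ne r_{x'})=L^{-d}\sum_kS(k)\mathcal E(k)\le b .
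\]
With \eqref{b} this gives $b\le\kappa+b/d$, so $b\le\kappa d/(d-1)$. \qed

\subsection{Proof of Theorem \ref{thm:nn}}
The inequality $2G_d<(d-1)(\Xi-1)$ is checked in Appendix \ref{app:num}. Since
$r_x^2=r_x$, Parseval's identity gives
$E_{L,h}[\bar r(1-\bar r)]=L^{-d}\sum_{k\ne0}S(k)$. For $d\ge3$ we have
$L^{-d}\sum_{k\ne0}1/\mathcal E(k)\to G_d/2d$. Theorem \ref{thm:ir} and
Proposition \ref{prop:mark}(iv) then yield
\begin{equation}\label{gap}
4\rho^1(\beta)\big(1-\rho^1(\beta)\big)\le\frac{2G_d\,\kappa(\beta)}{d-1}
\qquad\text{for all }\beta>0 .
\end{equation}

The condition $H>0$ reads $(1+w)/(1+w/s)<s^{1/d}$, which is equivalent to
$\beta<\bB$. By Proposition \ref{prop:mark}(v) and (F1),
\[
\beta_t:=\inf\{\beta:\rho^1(\beta)>1/2\}\in[\bB,\infty).
\]
We have $1/\kappa=(1+w)(1+w/s)-1$. So $\kappa$ is continuous and decreasing,
and $\kappa(\bB)=1/(\Xi-1)$. Let $\beta$ tend to $\beta_t$ from either side in
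\eqref{gap}. Both limits $\rho$ of $\rho^1$ satisfy
$4\rho(1-\rho)\le1-\Delta^2$. The left limit is at most $1/2$, hence at most
$(1-\Delta)/2$. The right limit equals $\rho^1(\beta_t)$ and is at least $1/2$,
hence at least $(1+\Delta)/2$.

It remains to bound the free state. Take $h=0$ and a box $\La$, and put
$f_\La(k)=|\La|^{-1}\sum_{x\in\La}e^{ik\cdot x}$. By \eqref{two} and Fourier
inversion,
\[
\frac1{|\La|^2}\sum_{x,y\in\La}\phi_\T(x\lra y)=
\frac1{L^{2d}}\sum_{x,y\in\T}\phi_\T(x\lra y)
+\frac{Q^2}{sL^d}\sum_{k\ne0}S(k)|f_\La(k)|^2 .
\]
Let $L\to\infty$. Comparing with wired boxes around $x$ and $y$ shows that the
first term on the right has upper limit at most $\theta^1(\beta)^2$. On the
left we compare with free boxes. Theorem \ref{thm:ir} gives
\[
\frac1{|\La|^2}\sum_{x,y\in\La}\phi^0_\beta(x\lra y)\le\theta^1(\beta)^2+
C_{d,Q}\,\kappa(\beta)\int_{[-\pi,\pi]^d}\frac{|f_\La(k)|^2}{\mathcal E(k)}\,dk .
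\]
Now let $\beta\uparrow\beta_t$ and use (F2). Then let $\La\uparrow\Z^d$, so
that the integral vanishes by dominated convergence. We obtain
$\theta^0(\beta_t)\le\lim_{\beta\uparrow\beta_t}\theta^1(\beta)$. \qed

\section{Sorting inequality and Peierls estimate}

Given $r^1,\dots,r^m\in\{0,1\}^\T$, let $r^{(1)}\ge\dots\ge r^{(m)}$ be their
sitewise decreasing rearrangement. We use the following theorem of Rinott and
Saks \cite{RS} and Aharoni and Keich \cite{AK}. If $f_n,f'_n$ are nonnegative
functions on $\{0,1\}^\T$, then
\begin{equation}\label{RS}
\prod_{n=1}^mf_n(r^n)\le\prod_{n=1}^mf'_n(r^{(n)})\ \text{ for all }
r^1,\dots,r^m
\quad\Longrightarrow\quad
\prod_{n=1}^m\sum_rf_n(r)\le\prod_{n=1}^m\sum_rf'_n(r).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sort}]
Let $\mathcal G$ be the group of the $m=2M^d$ maps $x\mapsto x+\ell n$ and
$x\mapsto(\ell-1,\dots,\ell-1)-x+\ell n$ of $\T$. They preserve $W$, because
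$J$ is even, and act on the cubes by $i\mapsto\pm i+n$. Let $A$ be the event in
the statement, and $A_g$ its image under $g\in\mathcal G$. Choose any
configurations $r^g\in A_g$, one for each $g$.

By Proposition \ref{prop:mark}(i), $\log W=\sum_{\{x,y\}}K_{xy}r_xr_y+U$ with
$U$ supermodular. The rearrangement can be carried out by repeatedly replacing
two configurations by their maximum and minimum. So it does not decrease the
sum of the values of $U$. For a pair of sites,
\[
\sum_nr^{(n)}_xr^{(n)}_y-\sum_gr^g_xr^g_y=D_{xy}:=
\min\big(\#\{g:r^g_x>r^g_y\},\ \#\{g:r^g_x<r^g_y\}\big).
\]
Hence
\begin{equation}\label{gain}
\sum_n\log W(r^{(n)})-\sum_g\log W(r^g)\ge\sum_{\{x,y\}}K_{xy}D_{xy}.
\end{equation}

Fix a link $\{p,p'\}$, and let $\mathcal F'$ consist of the links of
$\mathcal F$ that are translates of it. For $e\in\mathcal F'$ there is one
$g=g_e$ sending $(i_e,j_e)$ to $(p,p')$, and one $g'=g'_e$ sending it to
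$(p',p)$. These $2|\mathcal F'|$ group elements are distinct, since each of
them determines $e$.

In $B_p$ the density of $r^{g'}$ is at least $t_e+\eta$, and that of $r^g$ is
at most $t_e$. In $B_{p'}$ the roles are reversed. So each of the sets
\[
X_e=\{x\in B_p:r^{g'}_x=1,\ r^g_x=0\},\qquad
X'_e=\{y\in B_{p'}:r^g_y=1,\ r^{g'}_y=0\}
\]
has at least $\eta N$ elements. If $(x,y)\in X_e\times X'_e$, then $g'_e$ is
counted in the first set defining $D_{xy}$, and $g_e$ in the second. Thus
$D_{xy}\ge\#\{e\in\mathcal F':(x,y)\in X_e\times X'_e\}$, and
\[
\sum_{x\in B_p,\ y\in B_{p'}}D_{xy}\ge\eta^2N^2|\mathcal F'| .
\]

Now sum over all links $\{p,p'\}$. Each $e\in\mathcal F$ has $M^d$ translates.
By \eqref{link}, the right side of \eqref{gain} is at least
$\Theta:=\beta j_0\ga^d\eta^2N^2M^d|\mathcal F|$. Apply \eqref{RS} to the
functions $f_g=e^{\Theta/m}W{\bf 1}_{A_g}$ and $f'_n=W$. Since
$P_L(A_g)=P_L(A)$, we get $P_L(A)^m\le e^{-\Theta}$.
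\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:peierls}]
Put $\eta=\delta/(16R)$, and call a link $\{i,j\}$ \emph{steep} if
$|\xi_i-\xi_j|\ge2\eta$. A steep link satisfies the condition of Theorem
\ref{thm:sort} for some orientation and some threshold in
$\eta\Z\cap[0,1-\eta]$. There are at most $2/\eta$ such choices. By (A1), and
since $\ga^dN\ge(a/2)^d$, for small $\ga$ we have
\begin{equation}\label{steep}
P_L(n\text{ given links are steep})\le Q^{-cNn}.
\end{equation}

Call the cube $i$ \emph{anomalous} if $u_1<\xi_i\le u_2+\delta$ and
$\xi_j\le\xi_i+\delta/4$ for all $|j-i|\le R$. Condition on the spins outside
$B_i$, and put
\[
\bar\xi=\max_{0<|j-i|\le R}\xi_j,\qquad u=\max(u_1,\bar\xi-\delta/4).
\]
For $i$ to be anomalous we need $\xi_i\ge u$ and $u\le u_2+\delta$. Whatever
the spins in $B_i$ are, \eqref{riem} gives
$m_x\le\bar\xi+\delta/2\le u+\delta$ for $x\in B_i$. By Proposition
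\ref{prop:mark}(ii), these spins are dominated by independent ones of mean
$F_\beta(u+\delta)$. By Chernoff's bound and (A2), the conditional probability
that $i$ is anomalous is at most $Q^{-c_0N}$. Successive conditioning gives
\begin{equation}\label{anom}
P_L(n\text{ given cubes are anomalous})\le Q^{-c_0Nn}
\end{equation}
whenever their mutual distances exceed $R$.

Let $i$ be a contour cube, and suppose that no steep link has an endpoint
within distance $R$ of $i$. Two $*$-neighbors in this region are linked to a
common cube, so their densities differ by less than $4\eta$. Hence
$|\xi_j-\xi_i|\le\delta/4$ for $|j-i|\le R$. As one neighbor of $i$ has density
at most $u_2$, the cube $i$ is anomalous.

Choose $X'\subset X$ with mutual distances greater than $4R$ and with
$|X'|\ge(8R+1)^{-d}|X|$. If all cubes of $X'$ are contour cubes, then either
half of them are anomalous, or half of them have a steep link nearby. In the
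second case these links are distinct. There are at most $C^{|X'|}$ ways to
choose the cubes or the links. Now \eqref{steep} and \eqref{anom} give the
result, because $N\to\infty$ and $Q>2$.
\end{proof}

\section{Decay of connectivities and location of the transition}

\subsection{Proof of Proposition \ref{prop:alt}}
Let $\PP$ be a subsequential local limit of $P_{M\ell}$ as $M\to\infty$. It is
translation invariant and inherits Propositions \ref{prop:mark}(iii) and
\ref{prop:peierls}. Given $r$, the edges between marked sites are still
independent. At most $C^n$ $*$-connected sets of $n$ cubes contain a given
cube. So for small $\ga$ all contours are almost surely finite.

\begin{lemma}\label{lem:sea}
Almost surely, either all exterior cubes are low, or all exterior cubes $i$
have $\xi_i>u_2$.
\end{lemma}

\begin{proof}
Let $i$ be high and $j$ low. Let $V$ be the nearest-neighbor component of low
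cubes containing $j$, and $V'$ the component of $V^c$ containing $i$. Both $V'$
and its complement are connected. So the set of cubes of $V'$ having a nearest
neighbor outside $V'$ is $*$-connected, \cite{Ti}. These cubes are adjacent to
$V$, hence are high, and so they lie in a single contour $\Ga$. Since $\Ga$ is
finite and $d\ge2$, either $V'$ or its complement is contained in the bounding
box of $\Ga$. Thus $i$ and $j$ cannot both be exterior.

Finally, suppose $u_1<\xi_i\le u_2$, and let $i'$ be a nearest neighbor of $i$.
If $i'$ is low then $i$ is a contour cube, and otherwise $i'$ is one. In both
cases $i$ is not exterior.
\end{proof}

Let $\mathcal L$ be the event that all exterior cubes are low. It belongs to
the $\sigma$-field $\mathcal I$ of events depending on $r$ that are invariant
under $\ell\Z^d$.

\head{Case 1: $\PP(\mathcal L)<1$.} Let $X$ be a finite set of cubes, and let
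$\chi$ be the conditional probability given $\mathcal I$ that $X$ consists of
contour cubes. By the ergodic theorem, the $n$th moment of $\chi$ is a limit of
averages of the probability that $n$ translates of $X$ consist of contour
cubes. Almost all these families of translates are disjoint, so the moment is
at most $Q^{-c_1Nn|X|}$. Letting $n\to\infty$ gives $\chi\le Q^{-c_1N|X|}$
almost surely.

Hence $\PP'=\PP(\,\cdot\mid\mathcal L^c)$ also satisfies the Peierls estimate.
Summing over the contours whose hull contains the cube $0$, we find that this
cube is exterior with $\PP'$-probability $1-o(1)$. By Lemma \ref{lem:sea}, the
$\PP'$-mean of $\xi_0$ is at least $u_2-o(1)$.

On the other hand, an invariant event agrees almost surely with a tail event,
\cite[Proposition 14.9]{Ge}. So Proposition \ref{prop:mark}(iii) and (F1) give
$\PP'(r_x=1)\le\rho^1(\beta)$ for every $x$. This proves (O).

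\head{Case 2: $\PP(\mathcal L)=1$.} Call a site $x$ \emph{quiet} if
$m_x\le u_1+\delta$. For distinct sites we claim that
\begin{equation}\label{quiet}
\PP(x_1,\dots,x_n\text{ are marked and quiet})\le F_\beta(u_1+\delta)^n .
\end{equation}
It is enough to prove this for $P_L$. Write the event as
$A'\cap\{r_{x_n}=1\}$, where $A'$ does not depend on $r_{x_n}$. Quietness is a
decreasing event. So on $A'$ the sites $x_1,\dots,x_{n-1}$ are marked and
quiet, and $x_n$ is quiet, whatever the value of $r_{x_n}$. Proposition
\ref{prop:mark}(ii) and induction give \eqref{quiet}.

Let $D(\Ga)$ be the set of sites in the cubes within distance $R$ of the hull
of $\Ga$. Let $D^+(\Ga)$ be its $\ga^{-1}$-neighborhood. A site that lies in no
$D(\Ga)$ interacts only with low cubes, and is quiet by \eqref{riem}.

Take an open self-avoiding path of marked sites from $0$ to $x\ne0$. Follow it
until it first meets some $D(\Ga_1)$. Discard the piece from that vertex to the
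last vertex of the path in $D(\Ga_1)$, both included. Repeat with the rest of
the path. This produces distinct contours $\Ga_1,\dots,\Ga_k$, $k\ge0$, and
$k+1$ remaining pieces. Replace an empty piece by the first vertex of the next
discarded piece, or by $x$ if there is none. We obtain paths $\pi_j$ from $y_j$
to $y'_j$, $0\le j\le k$, such that
\begin{itemize}
\item $y_0=0$, $y'_k=x$, and $y'_{j-1},y_j\in D^+(\Ga_j)$ for $1\le j\le k$;
\item the paths $\pi_j$ having $n_j\ge1$ edges are disjoint and open, and all
their vertices are marked and quiet.
\end{itemize}

Fix such paths, and disjoint $*$-connected sets $\Ga_j$. Given $r$, an edge $e$
between marked sites is open with probability at most $\beta J_e$. For the
events depending on $r$, combine \eqref{quiet} and the Peierls estimate through
$\PP(A\cap A')\le\PP(A)^{1-\zeta}\PP(A')^\zeta$. The probability of the whole
pattern is at most
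\[
\prod_{j:\,n_j\ge1}\Big(\hat p^{\,n_j+1}\prod_{e\in\pi_j}\beta J_e\Big)
\prod_{j=1}^kQ^{-\zeta c_1N|\Ga_j|}.
\]
Summing over patterns gives, as a product of kernels on $\Z^d$,
\begin{equation}\label{sum}
\PP(0\lra x,\ r_0=1)\le\sum_{k\ge0}\big[(1+g)\big(q(1+g)\big)^k\big](0,x),
\end{equation}
where, by (A3), we may take
\[
g(y,y')=\frac{C_0}Q\sum_{n\ge1}\lambda^{n-1}J^{*n}(y'-y),\qquad
q(y,y')=\sum_{\Ga:\ y,y'\in D^+(\Ga)}Q^{-\zeta c_1N|\Ga|}.
\]
The last sum runs over all finite $*$-connected sets of cubes.

Choose $c>0$ with $\lambda e^c<1$, and use the submultiplicative norm
$\|f\|=\sup_y\sum_{y'}|f(y,y')|e^{c\ga|y-y'|}$. Since $J^{*n}\le C\ga^d$ is
supported in $|y|\le n/\ga$,
\[
\|g\|\le C,\qquad g(0,x)\le CQ^{-1}\ga^de^{-c\ga|x|}.
\]
There are at most $C^n$ sets $\Ga$ of size $n$ with $y\in D^+(\Ga)$, and each
$D^+(\Ga)$ has diameter at most $Cn/\ga$. Hence $\|q\|\le Q^{-c'N}$ for small
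$\ga$. The terms $k\ge1$ of \eqref{sum} therefore add up to at most
$CQ^{-c'N}e^{-c\ga|x|}$. For small $\ga$ we have $Q^{-c'N}\le Q^{-1}\ga^d$ for
all $Q>2$. Finally, comparison with free boxes gives
$\phi^0_\beta(0\lra x)\le Q\,\PP(0\lra x,\ r_0=1)$. This proves (D). \qed

\subsection{Proof of Theorem \ref{thm:kac}}
Write $\beta=\tau\bmf$. By compactness of $[Q_0,\infty]$, it suffices to treat
$Q$ in one of the neighborhoods $U$ provided by Lemma \ref{lem:adm}. Let
$\eps'$ be as in that lemma.

\head{Step 1: (D) holds at $\tau=1-\eps$.} By \eqref{bern},
\[
H\ge\log s-\tfrac\beta2(1-1/s)=(1-\tau)\log s>0 .
\]
So $\rho^1\le1/2$ by Proposition \ref{prop:mark}(v). Apply Proposition
\ref{prop:alt} with the level $u_2>1/2$ of Lemma \ref{lem:adm}(b). For small
$\ga$ condition (O) fails, so (D) holds. Then $\theta^0=0$, and (F3) gives
$\beta_c\ge(1-\eps)\bmf$.

From now on we use Lemma \ref{lem:adm}(a), where $u_2=(1-\eps)/2$. For small
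$\ga$, condition (O) then implies $\rho^1\ge\frac12-\eps>\frac1Q$.

\head{Step 2: (O) holds at $\tau=1+\eps'$.} Suppose that (D) holds instead. Let
$Z_\La$ be the free partition function in a box. Marking clusters as in
\eqref{two} shows that an edge $e=\{x,y\}$ is open with probability
$(1-e^{-\beta J_e})\,[\frac1Q+\frac sQ\phi^0_\La(x\lra y)]$. Hence
\[
\frac{\partial}{\partial\beta}\log Z_\La=
\sum_{\{x,y\}\subset\La}J_{xy}\Big[\frac1Q+\frac sQ\phi^0_\La(x\lra y)\Big].
\]
By monotonicity and (D), $\phi^0_\La(x\lra y)\le C\ga^d$ at all smaller values
of $\beta$. Integrating from $\beta=0$,
\[
|\La|^{-1}\log Z_\La\le\log Q+\frac\beta{2Q}+C\beta\ga^d .
\]
On the other hand $Z_\La=\sum_rW(r)\ge\sum_rW_I(r)$, with the weights taken on
$\La$. Apply Jensen's inequality with independent spins of mean $s/Q$, and use
\eqref{bern}:
\begin{align*}
\liminf_{\La\uparrow\Z^d}\frac{\log Z_\La}{|\La|}
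&\ge\log Q-\frac{s-1}Q\log s+\frac\beta{2Q^2}\Big(s^2+\frac1s\Big)\\
&=\log Q+\frac\beta{2Q}+\frac{Q-2}Q(\tau-1)\log s .
\end{align*}
The ratio $\beta/\log s$ is bounded for $Q\ge Q_0$. So the two bounds are
incompatible for small $\ga$, uniformly in $Q$. Thus (O) holds, and
$\beta_c\le(1+\eps')\bmf$.

\head{Step 3: both hold at $\beta_c$.} Let $1-\eps\le\tau\le1+\eps'$. If
$\beta<\beta_c$ then $\rho^1=1/Q$, so (D) holds. By (F2) it also holds at
$\beta_c$; if $\beta_c$ is the left endpoint, we use Step 1. If $\beta>\beta_c$
then $\theta^0>0$, so (D) fails and (O) holds. By (F1) it also holds at
$\beta_c$; if $\beta_c$ is the right endpoint, we use Step 2. \qed

\appendix

\section{The mean field equation}

\begin{lemma}\label{lem:adm}
Let $Q_0,\eps$ be as in Theorem \ref{thm:kac}, and let $Q_*\in[Q_0,\infty]$.
There are a neighborhood $U$ of $Q_*$ in $[Q_0,\infty]$ and numbers
$\eps'\in(0,\eps)$ and $u_1$ with the following properties. Here
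$\tau=\beta/\bmf$, and $Q$ ranges over the finite points of $U$.
\begin{itemize}
\item[(a)] The pairs with $1-\eps\le\tau\le1+\eps'$ form an admissible set for
the levels $u_1$ and $(1-\eps)/2$.
\item[(b)] The pairs with $\tau=1-\eps$ form an admissible set for $u_1$ and
some $u_2>1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{logit}
\log\frac{F_\beta(u)}{1-F_\beta(u)}=
\Big(\frac{2\tau(Qu-1)}{Q-2}-1\Big)\log s .
\end{equation}

Let $Q_*<\infty$, and first take $Q=Q_*$. At $\tau=1$ the right side of
\eqref{logit} is affine in $u$, and agrees with $\log\frac u{1-u}$ at $u=1/Q$
and at $u=1/2$. The latter function is strictly concave between these points.
So $F_{\bmf}(u)<u$ on $(1/Q,1/2)$. For $u>1/Q$, $F_\beta(u)$ is strictly
increasing in $\beta$. Hence at $\tau=1-\eps$ the inequality $F_\beta(u)<u$
holds on $(1/Q,1/2]$, and a little beyond $1/2$. Also $\bmf<Q$, because
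$\log s<\sinh\log s$. Choose
\[
1/Q<u_1<\min\{1/\bmf,\ (1-\eps)/2\}.
\]
Then $\bmf F_{\bmf}(u_1)<1$. These are strict inequalities on compact sets of
parameters. By continuity, (A1)--(A3) hold once $U,\eps',\delta,\zeta$ are
small.

Let $Q_*=\infty$. Then $\bmf/\log Q\to2$. By \eqref{logit},
$\log F_\beta(u)/\log Q\to2\tau u-1$, uniformly when $2\tau u$ stays bounded
away from $1$ from below. Take $u_1=1/10$ and $\eps'=\eps/5$, and in (b) take
$u_2=\frac12+\frac\eps4$. In both cases $2\tau(u_2+2\delta)<1$ for a small
$\delta\le1/100$. Since $I(u,p)\ge u\log(1/p)-\log2$, condition (A2) holds for
large $Q$. Finally $F_\beta(u_1+\delta)\le Q^{-3/4}$ for large $Q$. With
$\zeta=1/9$ this gives $\hat p\le Q^{-2/3}$, and (A3) follows.
\end{proof}

\section{The nearest-neighbor criterion}\label{app:num}

We check that $\Xi>1+2G_d/(d-1)$ in the cases of Theorem \ref{thm:nn}. With
$t=\frac12\log s$ and $t'=(1-1/d)t$, formula \eqref{Xi} reads
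$\Xi=(\sinh t/\sinh t')^2$. Since $t\coth t$ is increasing, $\Xi$ increases
with $Q$. It is therefore enough to consider the smallest $Q$ in each
dimension.

Rigorous lower bounds on $2d/G_d$ are given in
\cite[Table 2, row $(0,0)$]{HSS}. They yield
\[
G_3<1.51639,\qquad G_4<1.23947,\qquad G_5<1.15631,\qquad G_6<1.11697 .
\]
Evaluating \eqref{Xi} gives
\[
\begin{array}{c|ccc}
(d,Q)&(3,6)&(4,4)&(5,3)\\ \hline
\Xi&>2.527&>1.856&>1.585\\
1+2G_d/(d-1)&<2.517&<1.827&<1.579
\end{array}
\]

Let $d\ge6$ and $Q=3$. By convexity, $\sinh t\ge\sinh t'+\frac{t'}{d-1}\cosh t'$.
Since $t'\ge\frac5{12}\log2$, we have $t'\coth t'>1.027$. Hence
\[
\frac{d-1}2(\Xi-1)>1.027+\frac1{2(d-1)} .
\]
Next, $G_d=\sum_{n\ge0}q_{2n}(d)$, where the return probability $q_{2n}(d)$ is
the mean of $(d^{-1}\sum_i\cos k_i)^{2n}$ for independent uniform angles $k_i$.
By Jensen's inequality it is nonincreasing in $d$. We have $q_2=1/(2d)$ and
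$q_4=3(2d-1)/(2d)^3$. The bound on $G_6$ then gives
$\sum_{n\ge3}q_{2n}(6)<0.0146$. So for $d\ge6$,
\[
G_d<1.0146+\frac1{2d}+\frac3{4d^2}<1.022+\frac1{2(d-1)},
\]
which completes the verification.

The criterion fails for the pairs \eqref{exc}. In the two closest cases,
$\Xi\approx1.809$ against $1.826$ for $(4,3)$, and $\Xi\approx2.454$ against
$2.516$ for $(3,5)$.

\end{document}
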